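\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,sectsty}
\usepackage{palatino}
\def\mc#1{\mathcal{#1}}
\def\ts#1{\mathsf{#1}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\hat{\widehat}
\def\tilde{\widetilde}
\def\rw{\rightarrow}
\def\<{\langle}
\def\>{\rangle}
\def\phi{\varphi}
\def\one{\mathbf{1}}
\def\pf{\noindent\textbf{Proof: }}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\val}{val}
\newenvironment{mytitle}{\begin{center}\large\sc}{\end{center}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\sectionfont{\center\sc\normalsize}
\subsectionfont{\bf\normalsize}
\numberwithin{equation}{section}

\begin{document}

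\begin{mytitle} Depth-zero supercuspidal $L$-packets\\ in every residual characteristic \end{mytitle}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
DeBacker--Reeder and Kaletha constructed $L$-packets of depth-zero supercuspidal representations on inner forms of unramified $p$-adic groups, and proved their stability and endoscopic transfer for large $p$. We prove both properties for every $p$, including $p=2$, for every residue field, and for every inner form. The proof does not pass to the Lie algebra. It uses unramified base change and a comparison of modules over affine Hecke algebras.
\end{abstract}

An explicit construction of $L$-packets is tested by two predictions of the theory of endoscopy. The sum of the characters in a packet should be stable, and its other natural linear combinations should be lifts of stable characters of endoscopic groups. For the depth-zero supercuspidal packets of DeBacker and Reeder, these predictions were verified in \cite{DR09} and \cite{Kal09}. In \cite{Kal10}, Kaletha extended the packets and both results to the inner forms that come from isocrystals. The construction asks almost nothing of the $p$-adic field $F$, but the character identities ask a good deal. They are proved in \cite[\S4.3]{Kal10} when $p \geq (2+e)n$, where $e$ is the ramification degree of $F/\Q_p$ and $n$ is the dimension of a faithful representation, subject to further lower bounds on $p$ and on the size of the residue field, and for groups with connected center.

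In this paper we remove all of these hypotheses.

To state the result, let $F$ be any finite extension of $\Q_p$ and $G$ any unramified connected reductive $F$-group. Let $\phi : W_F \rw {^LG}$ be a tame elliptic parameter for which the centralizer of the image of inertia is a maximal torus, and let $S_\phi$ be the centralizer of $\phi$ in $\hat G$. Fix a hyperspecial vertex $o$. Each character $\rho$ of $S_\phi$ determines a basic class $b \in \mathbf{B}(G)$ and a supercuspidal representation $\pi_\rho$ of the inner form $G^b(F)$. For $s \in S_\phi$ one puts
\[ \Theta^s_{\phi,b} = e(G^b)\sum_{\rho \mapsto b} \rho(s)\Theta_{\pi_\rho}. \]
We prove (Corollary \ref{cor:packets}) that the functions $\Theta^1_{\phi,b}$ agree on stably conjugate elements, as $b$ varies, and that
\[ \Lift^{G^b}_H \Theta^1_{\phi^H,1} = \Theta^s_{\phi,b} \]
whenever $(H,s,\eta)$ is an unramified extended endoscopic triple and $\phi=\eta\circ\phi^H$. The lift is taken with the Whittaker normalization attached to $o$. This is a special case of Theorem \ref{thm:main}, which applies to all inner forms of $G$ and to non-singular, rather than just regular, characters of tori. On the elliptic set we obtain the identities for arbitrary Deligne--Lusztig virtual characters of elliptic tori (Theorem \ref{thm:ell}).

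Much has been proved since \cite{Kal10}. Fintzen, Kaletha and Spice \cite{FKS23} establish stability and endoscopic transfer for regular supercuspidal packets of any depth on tamely ramified groups, again for large $p$. At depth zero, the weakest hypotheses known to us are those of Kazhdan and Varshavsky \cite{KV12}, who continue their work \cite{KV06} by computing the transfer of Deligne--Lusztig functions. They assume that $p$ does not divide the order of the Weyl group and that the Lie algebra of the relevant finite torus has a regular rational element. They remark that no restriction on $p$ should be needed, but that their method does not reach the general case. Bezrukavnikov and Varshavsky \cite{BV21} give a geometric proof of stability and of the endoscopic decomposition over function fields, when $p$ exceeds twice the Coxeter number. In another direction, there are results on stability \cite{Fu} and endoscopic decomposition \cite{KV26} for elliptic Fargues--Scholze packets, and Cotner \cite{Cot26} has computed the Fargues--Scholze parameters of the representations considered here. These come close to our stability statement. As far as we know they do not identify the distribution on $H$ whose lift is $\Theta^s_{\phi,b}$, and we regard this identification for all $p$ as the main new result.

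The proofs in \cite{DR09}, \cite{Kal09}, \cite{Kal10}, \cite{KV12} and \cite{FKS23} move topologically unipotent elements to the Lie algebra and apply the Fourier transform. For bad $p$ this is not available, since unipotent and nilpotent classes need not correspond. We argue on the group instead. Given a stable character $\Psi$ of $H(F)$, we lift it both to $G(E)$ and to $H(E)$ by base change, where $E/F$ is unramified of large degree. The Iwahori-spherical parts of the two lifts are virtual modules over affine Hecke algebras. We show that the first is induced from the second, after a twist by $s^{\pm1}$. We then deform the parameter of the Hecke algebras to $1$. By Shintani descent, the characters of the resulting representations of affine Weyl groups are the pairings of $\Psi$ and its lift with unipotent Deligne--Lusztig characters. Since $\Psi$ is arbitrary, the formula for an induced character becomes the endoscopic identity for Green functions.

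Several of the ingredients are borrowed. To determine the Iwahori-spherical part of a transfer from Jacquet modules and the irreducibility of unitary principal series is the method of Clozel, Labesse and Hales \cite{Clo90,Lab90,Hal95}; see also \cite{LMW18}. Lemma \ref{lem:unique} is a twisted relative of the linear independence theorem of \cite{EM97}. The induction and deformation of modules are forms of Lusztig's reduction theorems \cite{Lus89}, as used in \cite{BM89} and \cite{Sol12}. The passage between $E$ and $F$ follows \cite{Kot86b}. That $s$ should appear as a central character of an affine Weyl group is the theme of \cite{Yun14} and \cite{BV21}. Our main inputs are spectral transfer \cite{Art96,MW16} and the ordinary and twisted fundamental lemmas \cite{Ngo10,Hal95,LMW18,LW}. All of them are known for every $p$.

Section \ref{sec:ell} defines the characters and states the identities on the elliptic set. Section \ref{sec:hecke} is purely algebraic and contains three lemmas on affine Hecke algebras. In Section \ref{sec:bc} we carry out the base change argument for groups with connected anisotropic center. Section \ref{sec:se} passes to general groups, then to elements that are not topologically unipotent, and finally to non-elliptic elements.

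We do not treat ramified groups, positive depth, or function fields. Since our result is uniform in $e$, the method of close fields \cite{BI26} may reach the last case, but we have not carried this out. For non-singular parameters that are not regular, we obtain only the identities attached to elements of the dual torus, as in \cite{FKS23}.

\tableofcontents

\section{Notation and conventions}

The field $F$ is a finite extension of $\Q_p$, with $p$ arbitrary. We write $O$ for its ring of integers, $\varpi$ for a uniformizer, $k$ for its residue field, $q$ for the cardinality of $k$, and $\Gamma$ for its absolute Galois group. Let $L$ be the completion of the maximal unramified extension $F^u$, and $\sigma$ the arithmetic Frobenius.

The group $G$ is unramified, that is, connected reductive, quasi-split, and split over $F^u$. We give it the $O$-structure of a hyperspecial vertex $o$, and fix a pinning over $O$ with Borel pair $(T,B)$. Let $X=X_*(T)=X^*(\hat T)$, let $R \supset R^+$ be the roots and the positive roots, and let $W$ be the Weyl group. In $\tilde W=X\rtimes W$ we write $\varpi^\lambda$ for the element $\lambda\in X$. The letter $G'$ denotes an inner form of $G$ with a fixed inner twist, and $A$ the maximal split central torus of $G$. We write $\rk$ for the $F$-rank, so that the Kottwitz sign is $e(G')=(-1)^{\rk G-\rk G'}$.

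An unramified extended endoscopic triple $(H,s,\eta)$ consists of an unramified endoscopic group $H$, its defining element $s\in Z(\hat H)^\Gamma$, and an unramified $L$-embedding $\eta:{^LH}\rw{^LG}$. Such an $\eta$ always exists \cite[Lemma 6.1]{Hal93}. We fix a pinning of $H$ over $O$ and identify $\hat T$ with the maximal torus of $\hat H$ in such a way that $R_H^+=R_H\cap R^+$. The Frobenius of $H$ then acts on $X$ by an element $\sigma_H\in W\sigma$.

By \emph{regular} element we mean strongly regular semi-simple element, and strongly $G$-regular when the element lies in $H$ and is being compared with $G$. The centralizer of a regular $\gamma$ is $T_\gamma$, and $D^G(\gamma)=\prod_{\alpha\in R}|\alpha(\gamma)-1|^{1/2}$. The connected centralizer of a semi-simple element $t$ is $G_t$. A compact element has a topological Jordan decomposition $\gamma=\gamma_s\gamma_u$, where $\gamma_s$ has finite order prime to $p$ and $\gamma_u$ is topologically unipotent. We call $\gamma$ \emph{integral} if it lies in a parahoric subgroup. A compact element is integral if and only if it is killed by the Kottwitz homomorphism to $\pi_1(G)$, and it then lies in the parahoric subgroup of each point that it fixes \cite{HR08}. Hence integrality is preserved by stable conjugacy, and passes from an element of $H(F)$ to the related elements of $G'(F)$.

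A virtual character is a finite complex linear combination of irreducible characters, viewed as a function on the regular set.

\section{The elliptic identity} \label{sec:ell}

\subsection{Deligne--Lusztig characters} \label{sec:dl}

Let $S$ be an unramified torus and $j:S\rw G'$ an $F$-embedding onto an elliptic maximal torus. Then $S(F)=A(F)S(O)$. By \cite{DeB06}, $j$ determines a vertex $x_j$ of the reduced building. Let $P_j$ be its parahoric subgroup and $\ts G_j$ the reductive quotient. The reduction $\ts S$ of $S$ is an elliptic maximal torus of $\ts G_j$. For a depth-zero character $\theta$ of $S(F)$, define a function on $G'(F)$ by
\[ f_{j,\theta}(ag)=\theta(a)R^\theta_{\ts S}(\bar g)\qquad (a\in A(F),\ g\in P_j) \]
and by zero outside $A(F)P_j$. Here $R^\theta_{\ts S}$ is the virtual character of \cite{DL76}. Write $j\sim j'$ if $j'$ is conjugate to $j$ under $P_j$. The function $f_{j,\theta}$ depends only on the equivalence class of $j$.

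Let $\mc J$ be the set of $F$-embeddings $S\rw G'$ in a given stable class. For $\gamma\in G'(F)$ regular elliptic, put
\[ \Theta_{j,\theta}(\gamma)=\sum_{g\in G'(F)/A(F)P_j}f_{j,\theta}(g^{-1}\gamma g),\qquad
S\Theta^{G'}_\theta(\gamma)=\sum_{j\in\mc J/\sim}f_{j,\theta}(\gamma). \]
The sums are finite because $\gamma$ fixes finitely many vertices. The $G'(F)$-orbit of $j$, taken modulo $\sim$, is $G'(F)/A(F)P_j$. Thus $S\Theta^{G'}_\theta$ is the sum of the $\Theta_{j,\theta}$ over $\mc J/G'(F)$. At topologically unipotent elements these functions do not depend on $\theta$.

The character $\theta$ is \emph{non-singular} if $\theta\circ N_{E/F}\circ\alpha^\vee$ is non-trivial on $O_E^\times$ for every root $\alpha$ of $S$, where $E/F$ is unramified and splits $S$. In that case $(-1)^{\rk G'-\rk S}f_{j,\theta}$ is the character of a representation of $A(F)P_j$ whose restriction to $P_j$ is inflated from a cuspidal representation. Its compact induction $\pi_{j,\theta}$ is a finite sum of irreducible supercuspidal representations; see \cite[\S4.4]{DR09} and \cite[\S3]{Kal19}. By Harish-Chandra's formula,
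\begin{equation} \label{eq:frob} \Theta_{\pi_{j,\theta}}=(-1)^{\rk G'-\rk S}\,\Theta_{j,\theta}\qquad\text{on the regular elliptic set.} \end{equation}

\subsection{Transfer factors} \label{sec:tf}

Let $(H,s,\eta)$ be an unramified triple and $\Delta$ a transfer factor \cite{LS87} for $(G',H)$. We always omit the term $\Delta_{IV}$. The lift of a stable function $\Psi$ on $H(F)$ is
\[ \Lift\Psi(\gamma)=\sum_{\gamma_H}\Delta(\gamma_H,\gamma)\frac{D^H(\gamma_H)}{D^{G'}(\gamma)}\Psi(\gamma_H), \]
where $\gamma_H$ runs over the stable classes related to $\gamma$.

Let $j_H:S\rw H$ and $j_0:S\rw G$ be related embeddings of an unramified maximal torus that is elliptic in $G$. Within their stable classes we choose both to be defined over $O$. From now on $\mc J$ is the set of $F$-embeddings $S\rw G'$ stably conjugate to $j_0$. Take $a$-data consisting of units, and $\chi$-data that are unramified, and trivial for asymmetric roots. Then $\Delta_{III_2}$ is an unramified character $\xi$ of $S(F)$, and for $j\in\mc J$ and regular $x\in S(F)$ we have
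\begin{equation} \label{eq:deltaj} \Delta(j_H(x),j(x))=\Delta(j_H,j)\,\xi(x)\prod_\alpha(-1)^{\val(\alpha(x)-1)}. \end{equation}
The product is over the symmetric $\Gamma$-orbits of roots outside $H$, and $\Delta(j_H,j)=\Delta_I\Delta_{III_1}$ does not depend on $x$. We take \eqref{eq:deltaj} as the definition of this constant.

Let $\Delta_0$ be the transfer factor for $(G,H)$ given by our pinning over $O$ \cite[\S7]{Hal93}. The splitting invariant of $j_0$ is represented by a cocycle in $S(O_{F^u})$ and so is trivial. Hence $\Delta_0(j_H,j_0)=1$. We use the following standard properties.
\begin{itemize}
\item[(T1)] If $G'$ is given as a pure or a rigid inner twist, then
\[ \Delta(\gamma_H,\gamma')=\Delta_0(\gamma_H,\gamma)\<\inv(\gamma,\gamma'),s\>^{-1} \]
is a transfer factor for $G'$. Here $\gamma\in G(F)$ is stably conjugate to $\gamma'$, and in the rigid case $s$ is replaced by a lift $\dot s$. Every inner form can be given as a rigid inner twist. See \cite[\S2.2]{Kal09} and \cite[\S\S3,5]{Kal16}.
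\item[(T2)] For $a\in A(F)$ one has $\Delta(a\gamma_H,a\gamma)=\xi(a)\Delta(\gamma_H,\gamma)$ \cite[\S4.4]{LS87}.
\item[(T3)] Let $\iota:G\rw G_2$ be a homomorphism of unramified groups that induces an isomorphism of adjoint groups. Let $(H_2,s_2,\eta_2)$ be an unramified triple for $G_2$ that pulls back to $H$, with $s_2$ mapping to $s$ modulo $Z(\hat G)^\Gamma$. Then $\Delta(\gamma_H,\gamma)/\Delta_2(\iota\gamma_H,\iota\gamma)$ is a constant times an unramified character of $\gamma_H$, so it is constant for integral $\gamma_H$. Indeed, only $\Delta_{III_2}$ sees more than the simply connected and adjoint groups. That term is functorial, and a change of $\eta$ multiplies it by an unramified character of $H(F)$.
\item[(T4)] If $M\subset G$ and $M'\subset H$ are corresponding standard Levi subgroups, then the factor $\Delta_0$ for $(G,H)$ restricts to the factor $\Delta_0$ for $(M,M')$.
\end{itemize}

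\subsection{Statement}

\begin{thm} \label{thm:ell} Let $\theta$ be any depth-zero character of $S(F)$.
\begin{enumerate}
\item If $\gamma\in G(F)$ and $\gamma'\in G'(F)$ are regular elliptic and stably conjugate, then $S\Theta^G_\theta(\gamma)=S\Theta^{G'}_\theta(\gamma')$.
\item For every regular elliptic $\gamma\in G'(F)$,
\[ \Lift S\Theta^H_\theta(\gamma)=\sum_{j\in\mc J/\sim}\Delta(j_H,j)f_{j,\theta\xi}(\gamma). \]
\end{enumerate}
\end{thm}

Here $S\Theta^H_\theta$ is formed with the stable class of $j_H$, and is stable by part 1. Part 2 does not depend on the normalization of $\Delta$. The proof is completed in Section \ref{sec:proof}. We will need the following results of Arthur, which are unconditional now that the fundamental lemma is known.

\begin{fct}[{\cite{Art93}, \cite[\S\S5,6]{Art96}}] \label{fct:arthur}
Call a linear combination of Arthur's elliptic tempered characters an \emph{elliptic character}. Unitary supercuspidal characters are examples.
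\begin{enumerate}
\item An elliptic character is determined by its restriction to the elliptic set.
\item An elliptic character of a quasi-split group is stable if that restriction is stable. The lift of a stable elliptic character from an elliptic endoscopic group is an elliptic character.
\item On a quasi-split group with anisotropic center, the restrictions of stable elliptic characters are dense among the stable functions on the elliptic set that are square-integrable for the elliptic inner product.
\end{enumerate}
\end{fct}

\section{Affine Hecke algebras} \label{sec:hecke}

\subsection{Twisted traces}

Fix an integer $n$ such that $\sigma^n$ and $\sigma_H^n$ act trivially on $X$. In this section $\<\sigma\>$ and $\<\sigma_H\>$ are cyclic groups of order $n$. For real $v\geq1$, let $\mc H(v)=\mc H_G(v)$ be the Hecke algebra of $\tilde W$, with basis $h_w$ and all parameters equal to $v$. Thus $\mc H(1)=\C[\tilde W]$. The Bernstein elements $e^\lambda$, equal to $v^{-\ell(\varpi^\lambda)/2}h_{\varpi^\lambda}$ for dominant $\lambda$, span a subalgebra $\mc A=\C[\hat T]$. The center of $\mc H(v)$ is $\mc A^W$. For a simple root $\alpha$ write $h_\alpha=h_{s_\alpha}$. The Bernstein relation says that $\mc H(v)$ embeds in $\C(\hat T)\rtimes W$ by
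\begin{equation} \label{eq:dl} h_\alpha-v=d_\alpha(s_\alpha-1),\qquad d_\alpha=\frac{1-ve^{-\alpha^\vee}}{1-e^{-\alpha^\vee}}. \end{equation}
Note that $d_\alpha+d_{-\alpha}=v+1$ for every root $\alpha$.

A \emph{twisted module} is a finite-dimensional module over $\mc H(v)\rtimes\<\sigma\>$. Its \emph{weights} are the eigencharacters $\chi\in\hat T$ of $\mc A$. We write $\chi=\chi_c|\chi|$ with $\chi_c$ unitary. A \emph{twisted trace} is a linear combination of functionals $h\mapsto\tr(h\sigma|V)$, with $V$ a twisted module. An irreducible twisted module that is reducible over $\mc H(v)$ contributes zero. So a twisted trace is a combination of the functionals given by $\sigma$-stable irreducible $\mc H(v)$-modules, each with a chosen action of $\sigma$. These functionals are linearly independent by Burnside's theorem.

For a standard Levi subgroup $M$, let $\mc H_M$ be the subalgebra generated by $\mc A$ and by the $h_\alpha$ with $\alpha$ simple in $M$. Let $\one_M$ be the idempotent in the Hecke algebra of $W_M$ that projects onto the common $v$-eigenspace of these $h_\alpha$. The \emph{spherical coefficients} of a twisted trace $\tau$ are the numbers $\tau(\one_Mz)$, where $M$ is $\sigma$-stable and $z\in\mc A^{W_M}$.

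\subsection{Uniqueness}

\begin{lem} \label{lem:unique} Assume that $v>1$ and that $Z(G)$ is connected. A twisted trace whose spherical coefficients vanish is zero. \end{lem}
\pf Write $\tau=\sum c_V\tr(\cdot\,\sigma|V)$, summed over distinct irreducible $\mc H(v)$-modules, with all $c_V\neq0$. Levi subgroups of $G$ have connected center. By induction on the semi-simple rank, $\tau$ vanishes on $\mc H_M$ for every proper $\sigma$-stable $M$.

We use the Langlands classification in the following form (\cite[XI.2]{BW}, \cite[\S2.2]{Sol12}). It attaches to an irreducible $V$, compatibly with $\sigma$, a standard Levi subgroup $M_V$, an irreducible $\mc H_{M_V}$-module $V^\flat$, and the length $\|V\|$ of the Langlands exponent modulo the center. The conditions $M_V=G$ and $\|V\|=0$ both say that $V$ is tempered modulo the center. The module $V^\flat$ occurs exactly once in the restriction of $V$. If it occurs in the restriction of another irreducible $V'$, then $\|V'\|>\|V\|$.

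Choose $V$ in $\tau$ with $\|V\|$ maximal. Then $M_V$ and $V^\flat$ are $\sigma$-stable, and $V^\flat$ has a non-zero coefficient in the restriction of $\tau$ to $\mc H_{M_V}$. Therefore $M_V=G$, and every $V$ in $\tau$ is tempered modulo the center.

The Iwahori--Matsumoto involution $h_\alpha\mapsto v-1-h_\alpha$, $e^\lambda\mapsto e^{-\lambda}$ commutes with $\sigma$ and preserves each $\mc H_M$. So the previous paragraph also applies to the composition of $\tau$ with this involution. Temperedness says that $\log|\chi|$ lies, modulo the center, in a certain cone containing no line, for all weights $\chi$. This now holds for both $\chi$ and $\chi^{-1}$. Hence $|\chi(\alpha^\vee)|=1$ for all roots $\alpha$ and all weights $\chi$ of the modules in $\tau$.

Since $Z(G)$ is connected, $\hat G$ has simply connected derived group. By Steinberg's theorem the stabilizer of $\chi$ in $W$ is generated by the $s_\alpha$ with $\chi(\alpha^\vee)=1$. By Kato's criterion \cite[Theorem 2.2]{Kat82}, the principal series $\mc H(v)\otimes_{\mc A}\chi$ is irreducible. So each $V$ in $\tau$ is a full principal series. It is determined by its central character $\chi_V$, and $\one_GV$ is a line on which $\sigma$ acts by a scalar $\epsilon_V\neq0$. Then $\sum c_V\epsilon_Vz(\chi_V)=0$ for all $z\in\mc A^W$, so the sum defining $\tau$ is empty. \qed

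\subsection{Deformation}

A \emph{family} is a collection of twisted $\mc H(v^r)$-modules $V_r$, for $0\leq r\leq1$, on a fixed vector space, in which the operators $e^\lambda$, $h_\alpha$, $\sigma$ are continuous in $r$. All the $h_w$ are then continuous in $r$, and $V_0$ is a representation of $\tilde W\rtimes\<\sigma\>$.

\begin{lem} \label{lem:deform} Every twisted $\mc H(v)$-module $V$ is the member $V_1$ of a family in which $V_r$ has the weights $\chi_c|\chi|^r$, for $\chi$ a weight of $V$, and $X$ acts semi-simply on $V_0$. \end{lem}
\pf Let $C\subset\hat T$ be a finite set of unitary elements that is stable under $W$ and $\sigma$ and contains every $\chi_c$. Fix a norm on $\mathrm{Hom}(X,\R)$ invariant under $W$ and $\sigma$. For small $\epsilon$, the map $(c,\nu)\mapsto c\exp\nu$ identifies the set of $(c,\nu)\in C\times\mathrm{Hom}(X,\C)$ with $\|\mathrm{Im}\,\nu\|<\epsilon$ with an open set $\mc U\subset\hat T$. Let $\mc O$ and $\mc K$ be the rings of holomorphic and meromorphic functions on $\mc U$. The algebra $\mc H^{an}=\mc O^W\otimes_{\mc A^W}\mc H(v)$ is the subalgebra of $\mc K\rtimes W$ generated by $\mc O$ and the $h_\alpha$. It acts on $V$, compatibly with $\sigma$, because $\mc A^W$ acts through a finite-dimensional quotient supported in $\mc U/W$.

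For $0<r\leq1$, the map $c\exp\nu\mapsto c\exp(r\nu)$ from $\mc U$ to itself commutes with $W$ and $\sigma$. Pulling back along it and using \eqref{eq:dl}, we get a homomorphism $\mc H(v^r)\rw\mc K\rtimes W$. It sends $e^\lambda$ to the function $c(\lambda)e^{r\nu(\lambda)}$, and $h_\alpha-v^r$ to $m_{\alpha,r}\cdot(h_\alpha-v)$, where
\[ m_{\alpha,r}=\frac{1-\zeta e^{r(l-a)}}{1-\zeta e^{-ra}}\cdot\frac{1-\zeta e^{-a}}{1-\zeta e^{l-a}},\qquad \zeta=c(\alpha^\vee)^{-1},\quad a=\nu(\alpha^\vee),\quad l=\log v. \]
If $\zeta\neq1$, none of the four factors vanishes when $\epsilon$ is small. If $\zeta=1$, put $g(x)=(e^x-1)/x$, which has no zero with $|\mathrm{Im}\,x|<2\pi$. Then
\[ m_{\alpha,r}=\frac{g(r(l-a))\,g(-a)}{g(-ra)\,g(l-a)}. \]
In both cases $m_{\alpha,r}$ lies in $\mc O$ and is continuous for $r\in[0,1]$. So the homomorphism lands in $\mc H^{an}$ and extends by continuity to $r=0$. Let $V_r$ be the pull-back of $V$. \qed

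\subsection{Induction} \label{sec:ind}

Let $\kappa\in\hat T$ be an element of finite order, fixed by $\sigma_H$, such that $R_H=\{\alpha\in R:\kappa(\alpha^\vee)=1\}$. For a rational function $z$ on $\hat T$ put $z^\kappa(\chi)=z(\kappa\chi)$. The map $z\mapsto z^\kappa$ on $\mc A$ extends to an automorphism of $\mc H_H(v)\rtimes\<\sigma_H\>$ that fixes $\sigma_H$ and the $h_\beta$.

Call $\chi\in\hat T$ \emph{neat} if the group $\chi_c(X)$ is torsion-free. Every $\chi$ has a neat power, and powers of neat elements are neat. If $\chi$ is neat and $\alpha\notin R_H$, then $(\kappa\chi)(\alpha^\vee)\neq1$. If $\chi$ is neat and $\chi_c$ has finite order, then $\chi_c=1$.

The set $W^H=\{u\in W:uR_H^+\subset R^+\}$ represents $W/W_H$ and is stable under $u\mapsto\sigma u\sigma_H^{-1}$. For a $\sigma$-stable standard Levi subgroup $M$, let $U_M\subset W^H$ represent those $W_M$-orbits in $W/W_H$ that are stable under this map. Let $\mu\in X$ be dominant and $\sigma$-fixed, with centralizer $M$. For $u\in U_M$, the elements $u^{-1}\mu$ and $\sigma_Hu^{-1}\mu$ are $H$-dominant and $W_H$-conjugate, hence equal. So $R_H\cap u^{-1}R_M$ is the root system of a $\sigma_H$-stable standard Levi subgroup $H_u$ of $H$, and $u\sigma_Hu^{-1}\in W_M\sigma$.

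\begin{lem} \label{lem:ind} Let $V$ be a twisted $\mc H_H(v)$-module with neat weights. The following formulas make $I(V)=\bigoplus_{u\in W^H}u\otimes V$ a twisted $\mc H_G(v)$-module. For $z\in\mc A$, $\alpha$ simple and $\beta=u^{-1}\alpha$,
\begin{align*}
z(u\otimes m)&=u\otimes(u^{-1}z)^\kappa m,\qquad\quad \sigma(u\otimes m)=\sigma u\sigma_H^{-1}\otimes\sigma_Hm,\\
(h_\alpha-v)(u\otimes m)&=\begin{cases}u\otimes(h_\beta-v)m&\text{if }\beta\in R_H,\\ s_\alpha u\otimes d^\kappa_{-\beta}m-u\otimes d_\beta^\kappa m&\text{if }\beta\notin R_H.\end{cases}
\end{align*}
The operation $I$ takes families with neat weights to families. For $v=1$, it is induction of $\kappa\otimes V$ from $\tilde W_H\rtimes\<\sigma_H\>$ to $\tilde W\rtimes\<\sigma\>$. For $z\in\mc A^{W_M}$,
\begin{equation} \label{eq:indsph} \tr\big(\one_Mz\sigma\,\big|\,I(V)\big)=\sum_{u\in U_M}\tr\big(\one_{H_u}(u^{-1}z)^\kappa\sigma_H\,\big|\,V\big). \end{equation}
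\end{lem}
\pf If $\beta\in R_H$, then $\beta$ is simple in $R_H^+$ and $s_\alpha u=us_\beta$. Otherwise $s_\alpha u\in W^H$. Let $\mc B$ be the localization of $\mc H_H(v)\rtimes\<\sigma_H\>$ at the central element $\prod_{\alpha\notin R_H}(1-e^{\alpha^\vee})$. By \eqref{eq:dl}, the free right $\mc B$-module $\bigoplus_uu\mc B$ inside $\C(\hat T)\rtimes(W\rtimes\<\sigma\>)$ is stable under left multiplication by $\mc H_G(v)\rtimes\<\sigma\>$. By neatness, the twist of $V$ by $\kappa$ is a $\mc B$-module. The tensor product of the two over $\mc B$ is $I(V)$, with the displayed formulas. The statements about families and about $v=1$ can be read off from these formulas.

We determine when $\sum u\otimes m_u$ lies in $\one_MI(V)$. Let $\alpha$ be simple in $M$. If $\beta\in R_H$, the condition at $u$ imposed by $h_\alpha$ is $h_\beta m_u=vm_u$. If $\beta\notin R_H$, it is that $d^\kappa_\beta$ and $d^\kappa_{-\beta}$ both kill $m_u-m_{s_\alpha u}$. As their sum is $v+1$, this means $m_u=m_{s_\alpha u}$. So $m_u$ is constant on each $W_M$-orbit.

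The root systems $u^{-1}R_M$ and $R_H\cap u^{-1}R_M$ are constant on an orbit. As $u$ runs over the orbit, the chambers of the positive systems $u^{-1}R_M^+$ tile the dominant chamber of $R_H\cap u^{-1}R_M$. Hence every simple root of the latter occurs as some $\beta$. The part of $\one_MI(V)$ supported on the orbit of $u\in U_M$ is therefore $\one_{H_u}V$. On it $z$ acts by $(u^{-1}z)^\kappa$ and $\sigma$ by $\sigma_H$. The remaining orbits are moved by $\sigma$ and contribute no trace. \qed

\section{Base change} \label{sec:bc}

\subsection{Commuting pairs} \label{sec:pairs}

A \emph{pair} $(\gamma',\vartheta)$ consists of a regular $\gamma'\in G(L)$ and an element $\vartheta\in G(L)\sigma$ that commutes with it. The geometric class of $\gamma'$ is defined over $F$. Since $G$ is quasi-split and tori over $L$ have trivial $H^1$, the pair is $G(L)$-conjugate to some $(\gamma,b\sigma)$ with $\gamma\in G(F)$ and $b\in T_\gamma(L)$ \cite{Kot82}. Let $\beta$ be the class of $b$ in $\mathbf B(T_\gamma)=X_*(T_\gamma)_\Gamma$ \cite{Kot85}, with $\lambda(\varpi)$ corresponding to $\lambda$ for unramified tori. Let $\kappa$ be the element $s^{\pm1}$ for which the pairing $\<\beta,s\>^{-1}$ of (T1) is $\kappa(\beta)$. For a stable function $\Psi$ on $H(F)$ put
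\[ \Lift\Psi(\gamma',\vartheta)=\sum_{\gamma_H}\Delta_0(\gamma_H,\gamma)\,\kappa(\beta)\,\frac{D^H(\gamma_H)}{D^G(\gamma)}\,\Psi(\gamma_H). \]
In each term, $\kappa$ is carried to $\hat T_\gamma^\Gamma$ by the admissible isomorphism $T_{\gamma_H}\cong T_\gamma$. By (T1) the result depends only on the conjugacy class of the pair.

This function has two specializations. If $\vartheta^n=\sigma^n$ for some $n>0$, then $\vartheta$ defines a pure inner twist $G^\vartheta$, and $\Lift\Psi(\cdot,\vartheta)$ is the lift of $\Psi$ to $G^\vartheta(F)$. If $E/F$ is unramified of degree $n$ and $\delta\in G(E)$ has regular norm $N\delta=(\delta\sigma)^n\sigma^{-n}$, we put
\[ \Lift_E\Psi(\delta)=\Lift\Psi(N\delta,\delta\sigma). \]
Kottwitz \cite{Kot10} proves that $\Delta_0(\gamma_H,\gamma)\kappa(\beta)$ is then the transfer factor for the twisted endoscopic datum of $(\mathrm{Res}_{E/F}G,\sigma)$ attached to $(H,s,\eta)$. Other sign conventions at most replace $s$ by $s^{-1}$ in this datum. The next two facts are twisted spectral transfer and the twisted fundamental lemma for this datum. Both hold for all $p$.

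\begin{fct}[{\cite[Ch.~XI]{MW16}; see also \cite[\S1.5]{LMW18}}] \label{fct:spec}
If $\Psi$ is a stable tempered virtual character of $H(F)$, then $\Lift_E\Psi$ is a finite linear combination of twisted characters of $\sigma$-stable irreducible representations of $G(E)$.
\end{fct}

\begin{fct}[{\cite{LMW18}, \cite{LW}, \cite[\S A.3]{Kot10}}] \label{fct:fl}
Assume that $E$ splits $G$ and $H$, and that $\eta(\sigma)^n=\sigma^n$. Let $\Psi$ be a stable virtual character of $H(F)$ whose spherical constituents have Satake parameters $\chi_i\in\hat T$ and coefficients $a_i$. Give $G(O_E)$ volume one, and let $f_z$ be the spherical function on $G(E)$ with Satake transform $z\in\mc A^W$. Then
\[ \int_{G(E)}f_z(\delta)\Lift_E\Psi(\delta)\,d\delta=\sum_ia_i\,z(\kappa\cdot N\chi_i),\qquad N\chi=\prod_{i=0}^{n-1}\sigma_H^i(\chi). \]
\end{fct}

As a check on the normalizations, the exponent of $\kappa$ is the one forced by the case of a torus. For $z=1$ the formula is equivalent to the ordinary fundamental lemma, by \cite{Kot86b}.

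\medskip
\emph{For the rest of Section \ref{sec:bc}, the center of $G$ is connected and anisotropic, and $H$ is elliptic.} Then $Z(\hat H)^\Gamma$ is finite. So $\kappa$ has finite order, $\eta(\sigma)^n=\sigma^n$ for sufficiently divisible $n$, and $|\Delta_0|=1$. Moreover $W_H$ is the full stabilizer of $\kappa$ in $W$, by Steinberg's theorem.

\subsection{The Iwahori-spherical part of a lift}

Fix a stable tempered virtual character $\Psi$ of $H(F)$, and let $n$ be sufficiently divisible. The standard Iwahori subgroup of $G(E)$ is $\sigma$-stable and has Hecke algebra $\mc H_G(q^n)$. By Fact \ref{fct:spec}, integration against $\Lift_E\Psi$ is a twisted trace $\tau_G$ on this algebra. Regarding $H$ as its own endoscopic group, we obtain in the same way a twisted trace $\tau_H$ on $\mc H_H(q^n)$.

For a $\sigma_H$-stable standard Levi subgroup $M'$ of $H$, let $\Psi_{M'}$ be the normalized Jacquet module of $\Psi$. Let $\chi_{M',i}$ and $a_{M',i}$ be the Satake parameters and coefficients of its spherical constituents. These do not depend on $n$.

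\begin{lem} \label{lem:sph} For $z\in\mc A^{W_{M'}}$ and $z\in\mc A^{W_M}$ respectively,
\[ \tau_H(\one_{M'}z)=\sum_ia_{M',i}\,z(N\chi_{M',i}),\qquad \tau_G(\one_Mz)=\sum_{u\in U_M}\tau_H\big(\one_{H_u}(u^{-1}z)^\kappa\big). \]
\end{lem}
\pf Let $\Theta_M$ be the combination of twisted characters of $M(E)$ obtained from $\Lift_E\Psi$ by the normalized Jacquet functor. On Iwahori invariants that functor is restriction to $\mc H_M$. So $\tau_G(\one_Mz)$ is the value of $\Theta_M$ on the spherical function $f_z$ of $M(E)$.

For $u\in U_M$, conjugating $s$ and $\eta$ by a lift of $u$ makes $H_u$ an unramified endoscopic group of $M$. We claim that each $\Psi_{H_u}$ is stable and that
\begin{equation} \label{eq:jac} \Theta_M=\sum_{u\in U_M}\Lift^M_E\Psi_{H_u}. \end{equation}
Let $m\in M(E)$ have regular norm, conjugate in $M(L)$ to $\gamma\in M(F)$. Suppose first that $\gamma$ strictly contracts the unipotent radical of the standard parabolic subgroup of $M$. Casselman's theorem \cite{Cas77}, in its twisted form \cite[Prop.~7.4]{Rog88}, gives
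\[ D^M(\gamma)\Theta_M(m)=D^G(\gamma)\Lift_E\Psi(m). \]
Conjugate $T_\gamma$ to $T$ inside $M(\bar F)$. The stable classes $\gamma_H$ related to $\gamma$ correspond to the Galois-fixed cosets $uW_H$, by $\gamma_H=u^{-1}\gamma$, where $\Gamma$ acts on the left through $W_M\rtimes\Gamma$. Sorted by $W_M$-orbits, they are the stable classes in the groups $H_u(F)$, $u\in U_M$, that are related to $\gamma$ in $M$. Each of them strictly contracts the unipotent radical belonging to $H_u$. Hence $D^H\Psi=D^{H_u}\Psi_{H_u}$ at such an element, by \cite{Cas77}. With (T4), this proves \eqref{eq:jac} at $m$. It also shows that $\Psi_{H_u}$ is stable on contracting elements.

For general $m$, choose a strictly contracting element $a$ of the split center of $M(F)$. Evaluated at $a^im$, both sides of \eqref{eq:jac} are exponential polynomials in $i\in\mathbb Z$, because Jacquet modules have finite length and $\Delta_0$ transforms under central elements by a character. They agree for large $i$, hence for $i=0$. Stability of $\Psi_{H_u}$ extends in the same way.

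Now apply Fact \ref{fct:fl} to each $(M,H_u)$. We get
\[ \tau_G(\one_Mz)=\sum_{u\in U_M}\sum_ia_{H_u,i}\,(u^{-1}z)^\kappa(N\chi_{H_u,i}). \]
Connectedness of the center was not used. So the same formula for the group $H$ and its trivial endoscopic triple is the first assertion, and the second follows. \qed

\medskip
Write $\tau_H=\tau'+\tau''$, where $\tau'$ collects the irreducible modules with neat weights. This is a condition on the central character. If $\tau'=\sum c_i\tr(\cdot\,\sigma_H|V_i)$, put $I(\tau')=\sum c_i\tr(\cdot\,\sigma|I(V_i))$.

\begin{pro} \label{pro:induced} For sufficiently divisible $n$ we have $\tau_G=I(\tau')$. \end{pro}
\pf Each $N\chi_{M',i}$ is the $(n/d)$-th power of an element independent of $n$, where $d$ is the order of $\sigma_H$ on $X$. So we may assume that all of them are neat. Choose $z_0\in\mc A^{W_H}$ with value $1$ at the central characters in $\tau''$, and value $0$ at those in $\tau'$ and at all $N\chi_{M',i}$. By Lemma \ref{lem:sph},
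\[ \tau''(\one_{M'}z)=\tau_H(\one_{M'}zz_0)=0. \]
Thus $\tau'$ and $\tau_H$ have the same spherical coefficients. By Lemma \ref{lem:sph} and \eqref{eq:indsph}, so do $I(\tau')$ and $\tau_G$. Apply Lemma \ref{lem:unique}. \qed

\subsection{Shintani descent}

This subsection uses only that the center is anisotropic, so it applies to $H$ as well. Let $\mc C_G$ be the set of conjugacy classes of pairs with $\gamma$ elliptic. Above the stable class of $\gamma$, it is the finite group $\mathbf B(T_\gamma)=H^1(F,T_\gamma)$. It is also the disjoint union of the sets of regular elliptic classes in the pure inner twists of $G$. Put
\[ (\Theta_1,\Theta_2)=\int D^G(\gamma)^2\sum_{\beta\in\mathbf B(T_\gamma)}\Theta_1(\gamma,\beta)\overline{\Theta_2(\gamma,\beta)}\,d\gamma. \]
The integral is over stable classes, and $d\gamma$ is given locally by the Haar measure of mass one on $T_\gamma(F)$.

Lift the elements of $\tilde W$ to the group generated by the $\lambda(\varpi)$ and the Tits lifts of $W$. This group is an extension of $\tilde W$ by a finite group. Call $y\in W\sigma$ \emph{elliptic} if $X^y=0$. For such $y$ and $\lambda\in X$, the lift $\vartheta$ of $\varpi^\lambda y$ satisfies $\vartheta^n=\sigma^n$ for sufficiently divisible $n$. The torus $T$ with Frobenius $y$ is an anisotropic unramified torus $S$, and it comes with an embedding $j_\lambda$ into $G^\vartheta$. For $\lambda=0$, Lang's theorem in $G(O_L)$ turns this into an embedding $j_0:S\rw G$ over $O$. We have
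\[ \inv(j_0,j_\lambda)=\lambda\in X_y=H^1(F,S), \]
where $X_y$ denotes the coinvariants. So the $j_\lambda$, for $\lambda\in X_y$, represent the rational classes in the stable class of $j_0$, in all pure inner twists together.

Let $\Theta_{\lambda,y}$ be the function on $\mc C_G$ that equals $\Theta_{j_\lambda,1}$ on $G^\vartheta(F)$ and vanishes on the other twists. It is real-valued. It is square-integrable because normalized orbital integrals are bounded.

\begin{pro} \label{pro:shintani} Fix $\lambda$ and an elliptic $y$, and let $n$ be sufficiently divisible. Suppose that $\tau_G=\sum c_i\tr(\cdot\,\sigma|V_i)$, and that each $V_i$ is the member $r=1$ of a family $V_{i,r}$. Then
\[ (\Lift\Psi,\Theta_{\lambda,y})=\sum_ic_i\tr(\varpi^\lambda y\,|\,V_{i,0}). \]
\end{pro}
\pf Both sides are unchanged when $\varpi^\lambda y$ is conjugated by $\tilde W$. So we may assume that its unique fixed point $x$ in the apartment lies in the closed base alcove. Then $\varpi^\lambda y=w\omega\sigma$, where $\omega$ has length zero, $\omega\sigma$ fixes $x$, and $w$ lies in the finite group $W_x$ generated by the simple affine reflections that fix $x$. Let $P\supset\mc I$ be the parahoric subgroup of $x$ and the standard Iwahori subgroup in $G(L)$. The lift $\vartheta=\dot\omega\sigma$ normalizes both, and we may assume $\vartheta^n=\sigma^n$. By Lang's theorem in $P$, the embedding $j_\lambda$ becomes an embedding into $G^\vartheta$ with parahoric subgroup $P^\vartheta$ and reduction of type $w$. Thus $f_{j_\lambda,1}$ is the inflation of the Deligne--Lusztig character $R_w$.

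Since $\ts S$ is elliptic, $R_w$ is killed by every proper Harish-Chandra restriction. Since $x$ is a vertex of $G^\vartheta$, parabolic descent then shows that the non-elliptic regular orbital integrals of $f_{j_\lambda,1}$ vanish. By the Weyl integration formula,
\begin{equation} \label{eq:avg} (\Lift\Psi,\Theta_{\lambda,y})=\int_{P^\vartheta}\Lift\Psi(\gamma,\vartheta)R_w(\bar\gamma)\,d\gamma. \end{equation}
Here and below, compact groups have mass one.

Put $P_E=P\cap G(E)$. Given $\gamma\in P^\vartheta$, write $\gamma=\vartheta^n(g)^{-1}g$ with $g\in P$, and put $\delta=g\vartheta(g)^{-1}\in P_E$. This is Shintani's bijection between the conjugacy classes of $P^\vartheta$ and the $\vartheta$-conjugacy classes of $P_E$. It preserves measure. Indeed, on each congruence quotient of $P$, which is a connected algebraic group, it preserves the orders of centralizers. Moreover $g$ conjugates the pair $(\gamma,\vartheta)$ to $(N(\delta\dot\omega),\delta\dot\omega\sigma)$, so that $\Lift\Psi(\gamma,\vartheta)=\Lift_E\Psi(\delta\dot\omega)$.

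For $w'\in W_x$, let $n_{w'}(\delta)$ be the number of cosets $g'\mc I$, with $g'\in P_E$, such that $g'^{-1}\delta\vartheta(g')\in\mc Iw'\mc I$. By twisted invariance,
\[ \tau_G(h_{w'}h_\omega)=\int_{P_E}\Lift_E\Psi(\delta\dot\omega)\,n_{w'}(\delta)\,d\delta. \]
Translation by $g^{-1}$ identifies these cosets with the fixed points of $\bar\gamma^{-1}\vartheta^n$ on the Deligne--Lusztig variety of $w'$. For sufficiently divisible $n$, their number is
\[ n_{w'}(\delta)=\sum_{\ts E}\tr\big(h_{w'}\vartheta\,\big|\,\ts E(q^n)\big)R_{\ts E}(\bar\gamma),\quad\text{where}\quad R_{\ts E}=\frac1{|W_x|}\sum_{w''\in W_x}\tr(w''\vartheta|\ts E)R_{w''}. \]
This is the formula of Asai, Digne--Michel and Lusztig (\cite[III.2.3]{DM85}, \cite[Ch.~2]{Lus84}), with $n$ chosen to kill the roots of unity in the Frobenius eigenvalues. In it, $\ts E$ runs over the $\vartheta$-stable irreducible representations of $W_x$, each extended over $\Q$ to $W_x\rtimes\<\vartheta\>$, and $\ts E(v)$ is the corresponding module of the Hecke algebra. We conclude that
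\begin{equation} \label{eq:mE} \tau_G(h_{w'}h_\omega)=\sum_{\ts E}m_{\ts E}\tr\big(h_{w'}\vartheta\,\big|\,\ts E(q^n)\big),\quad m_{\ts E}=\int_{P^\vartheta}\Lift\Psi(\gamma,\vartheta)R_{\ts E}(\bar\gamma)\,d\gamma. \end{equation}

On the other hand, the Hecke algebra of $W_x$ with parameter $q^{nr}$ is semi-simple for all $r\in[0,1]$. Therefore
\[ \tr(h_{w'}h_\omega\sigma\,|\,V_{i,r})=\sum_{\ts E}m_{i,\ts E}(r)\tr\big(h_{w'}\vartheta\,\big|\,\ts E(q^{nr})\big), \]
where $m_{i,\ts E}(r)$ is the trace of an operator of order dividing $n$ on a multiplicity space. This number is continuous in $r$ and lies in a finite set, so it is constant. Comparing with \eqref{eq:mE} at $r=1$ gives $\sum_ic_im_{i,\ts E}=m_{\ts E}$. At $r=0$ we obtain
\[ \sum_ic_i\tr(w\omega\sigma\,|\,V_{i,0})=\sum_{\ts E}m_{\ts E}\tr(w\vartheta|\ts E). \]
Since $R_w=\sum_{\ts E}\tr(w\vartheta|\ts E)R_{\ts E}$, this is the right hand side of \eqref{eq:avg}. \qed

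\subsection{The unipotent identity}

\begin{pro} \label{pro:unip} Let $y\in W_H\sigma_H$ be elliptic, and put
\[ \Phi=\sum_{\lambda\in X_y}\kappa(\lambda)\Theta_{\lambda,y},\qquad\Phi^H=\sum_{\lambda\in X_y}\Theta^H_{\lambda,y}. \]
Let $\Phi^H_{st}$ be the average of $\Phi^H$ over each stable class in $\mc C_H$. Then $\Phi=\Lift\Phi^H_{st}$.
\end{pro}
\pf We first compute some inner products. Let $\Psi$ be as before. Take $n$ so divisible that Propositions \ref{pro:induced} and \ref{pro:shintani} apply, the latter to $G$ and $H$, to all elliptic elements $y'$, and to representatives of $X_{y'}$. Deform the modules in $\tau'$ and $\tau''$ by Lemma \ref{lem:deform}, and denote the resulting twisted traces of $\tilde W_H$ at $r=0$ by $\tau_0'$ and $\tau_0''$, viewed as functions on $\tilde W_H\sigma_H$.

For elliptic $y'\in W_H\sigma_H$, only the weights fixed by $y'$ contribute to the trace of $\varpi^\lambda y'$, and these have finite order. The weights in $\tau'_0$ are neat, so $\tau_0'(\varpi^\lambda y')$ is a number $c(y')$ independent of $\lambda$. The weights in $\tau_0''$ are non-trivial, so $\sum_{\lambda\in X_{y'}}\tau_0''(\varpi^\lambda y')=0$. Proposition \ref{pro:shintani} for $H$ gives
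\begin{equation} \label{eq:ipH} \sum_{\lambda\in X_{y'}}(\Psi,\Theta^H_{\lambda,y'})=|X_{y'}|\,c(y'). \end{equation}
By Proposition \ref{pro:induced} and Lemma \ref{lem:ind}, applying $I$ to the families for $\tau'$ gives families for $\tau_G$. So for every elliptic $y'\in W\sigma$, Proposition \ref{pro:shintani} and the formula for an induced character give
\begin{equation} \label{eq:ipG} (\Lift\Psi,\Theta_{\lambda,y'})=\sum_{\substack{u\in W^H\\u^{-1}y'u\in W_H\sigma_H}}\kappa(u^{-1}\lambda)\,c(u^{-1}y'u). \end{equation}

Next we decompose $L^2(\mc C_G)$. The characters of $\mathbf B(T_\gamma)$ are the elements $\kappa'\in\hat T_\gamma^\Gamma$. Each defines an elliptic endoscopic group $H'$. As the stabilizer of $\kappa'$ in $W$ is $W_{H'}$, this group is unramified and depends only on the $W$-orbit of $\kappa'$. Fix one triple for each orbit that occurs, and our given triple for the orbit of $\kappa$. For the same reason, the couples $(\gamma,\kappa')$ correspond bijectively to the regular elliptic stable classes in these groups $H'$. By Fourier analysis on $\mathbf B(T_\gamma)$, and because $|\Delta_0|=1$, the maps $\Lift$ define a unitary isomorphism
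\begin{equation} \label{eq:iso} \bigoplus_{(H',\kappa')}L^2(\mc C_{H'})^{st}\rw L^2(\mc C_G). \end{equation}
Here the superscript denotes the functions that do not depend on $\beta$.

Let $\Psi'$ be a stable elliptic character of $H'(F)$. Apply \eqref{eq:ipG} to $(H',\kappa',\Psi')$ and $y'=y$, multiply by $\kappa(\lambda)^{-1}$, and sum over $X_y$. Only the terms with $u\kappa'=\kappa$ survive. Hence $(\Lift\Psi',\Phi)=0$ unless $(H',\kappa')=(H,\kappa)$. In that case only $u=1$ survives, and by \eqref{eq:ipH} and \eqref{eq:iso},
\[ (\Lift\Psi',\Phi)=|X_y|\,c(y)=(\Psi',\Phi^H)=(\Psi',\Phi^H_{st})=(\Lift\Psi',\Lift\Phi^H_{st}). \]
So $\Phi-\Lift\Phi^H_{st}$ is orthogonal to every $\Lift\Psi'$. These span a dense subspace, by \eqref{eq:iso} and Fact \ref{fct:arthur}(3). The difference is locally constant, and therefore zero. \qed

\section{Stability and endoscopic transfer} \label{sec:se}

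We return to the setting of Section \ref{sec:ell}, with no assumption on the center.

\subsection{Topologically unipotent elements} \label{sec:tu}

\begin{pro} \label{pro:tu} Theorem \ref{thm:ell} holds at topologically unipotent elements. \end{pro}
\pf We may take $\theta=1$. Let $Z=Z(G)$, viewed as a subgroup of $S$, and put
\[ G_1=(G\times S)/Z,\qquad G_2=G_1/A, \]
with $Z$ embedded anti-diagonally. Define $G'_i$, $H_i$, $S_i$ in the same way, still dividing by $Z$. The center of $G_2$ is $S/A$, which is connected and anisotropic. Multiplication $S_1\rw S$ is a retraction, so $s\in\hat S^\Gamma$ lifts to $s_1\in\hat S_1^\Gamma$. After multiplying $s$ by an element of $Z(\hat G)^\Gamma$, we may assume that it is trivial on $X_*(A)$. Then $s_1$ lies in $\hat S_2^\Gamma$ and makes $H_2$ an elliptic unramified endoscopic group of $G_2$. Write $\iota$ for the maps $G'\rw G_2'$ and $H\rw H_2$.

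We show that each part of the proposition for $G_2$ implies the same part for $G$. The embeddings $j\in\mc J$ correspond bijectively to the embeddings $j_2\in\mc J_2$, since both are determined by their images in the adjoint group. The bijection preserves vertices. It also preserves $\sim$, because $P_{j_2}=\iota(P_j)j_2(S_2(O))$. The kernel of $\pi_1(G)\rw\pi_1(G_2)$ is the torsion-free group $X_*(A)$, so a compact $\gamma$ is integral if and only if $\iota\gamma$ is. Green functions depend only on the adjoint group. Hence
\[ f_{j,1}(\gamma)=f_{j_2,1}(\iota\gamma) \]
for topologically unipotent $\gamma$, and the same holds for $H$. When $\iota\gamma$ is regular, the stable classes related to $\gamma$ and to $\iota\gamma$ correspond under $\iota$. Only integral $\gamma_H$ contribute to the lift. By (T3) and \eqref{eq:deltaj}, the values $\Delta(\gamma_H,\gamma)$ and $\Delta(j_H,j)$ differ from their analogs for $G_2$ by one and the same constant. So the identities for $G_2$ give those for $G$ at every $\gamma$ with $\iota\gamma$ regular. Such $\gamma$ are dense and both sides are locally constant, so the identities hold in general.

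Now assume that $Z(G)$ is connected and anisotropic. Then $H^2(F,Z(G))=0$, so $G'$ is a pure inner twist. Normalize $\Delta$ by (T1). The embedding $j_H$ corresponds to an elliptic $y\in W_H\sigma_H$, and $\Delta(j_H,j_\lambda)=\kappa(\lambda)$. So the function $\Phi$ of Proposition \ref{pro:unip} restricts on $G'(F)$ to $\sum_{j\in\mc J/\sim}\Delta(j_H,j)f_{j,1}$. For $H=G$ and $s=1$, that proposition says that $\Phi$ is constant on stable classes. This is part 1 for such $G$, and hence for every unramified group. Applied to $H$, part 1 shows that $\Phi^H_{st}=S\Theta^H_1$ at topologically unipotent elements. Proposition \ref{pro:unip} now gives part 2. \qed

\subsection{Preparatory lemmas}

Let $t\in S(O)$ have finite order prime to $p$. We identify it with its images under $j_0$ and $j_H$. The groups $G_t$ and $H_t$ are reductive over $O$ and contain $S$ as an elliptic maximal torus. The element $s\in\hat S^\Gamma$ makes $H_t$ an endoscopic group of $G_t$ \cite[\S1.4]{LS90}. Choose an unramified $L$-embedding for it, and let $\Delta_{0,t}$ be the transfer factor given by a pinning over $O$. If $u$ is topologically unipotent in $G_t$ and $tu$ is regular, then $D^G(tu)=D^{G_t}(u)$.

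The descent theorem of \cite{LS90} compares $\Delta_0$ and $\Delta_{0,t}$ only near $t$. We need the comparison on a larger set, which for small $p$ contains wildly ramified elements. It can be read off from the fundamental lemma.

\begin{lem} \label{lem:desc} Let $u_H\in H_t(F)$ be topologically unipotent and integral in $H_t$, and let $u\in G_t(F)$ be related to it, with $tu$ regular in $G$. Then $\Delta_0(tu_H,tu)=\Delta_{0,t}(u_H,u)$. \end{lem}
\pf We recall the argument of \cite[Prop.~7.1]{Kot86a}. Let $g\in G(\bar F)$ be such that $gtg^{-1}\in G(O)$ and the coset $gG_t$ is defined over $F$. The elements $t$ and $gtg^{-1}$ have order prime to $p$, so they lie in maximal tori over $O_{F^u}$ and are conjugate under $G(O_{F^u})$. Every component of the centralizer of $t$ meets $G(O_{F^u})$. Hence $gG_t$ meets $G(O_{F^u})$, and by Lang's theorem it meets $G(O)$.

It follows that a rational class in the stable class of $tu$ meets $G(O)$ only if it contains $tu_1$ for some $u_1$ stably conjugate to $u$ in $G_t$. The $G_t(F)$-class of $u_1$ is determined by its invariant in $H^1(F,T_u)$. It also follows that $O_{tu_1}(1_{G(O)})=O_{u_1}(1_{G_t(O)})$, when both compact groups have volume one. The same statements hold for $H$.

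The fundamental lemma holds for all $p$ \cite{Ngo10,Hal95}. Applied to $(G,H)$ at $tu_H$, it now reads
\[ D^{H_t}(u_H)\,SO_{u_H}(1_{H_t(O)})=\sum_{u_1}\Delta_0(tu_H,tu_1)\,D^{G_t}(u_1)\,O_{u_1}(1_{G_t(O)}). \]
Applied to $(G_t,H_t)$ at $u_H$, it gives the same equation with $\Delta_{0,t}(u_H,u_1)$ in place of $\Delta_0(tu_H,tu_1)$. By (T1), the ratio of these two factors does not depend on $u_1$. The left hand side is positive, because a topologically unipotent element of a parahoric subgroup lies in an Iwahori subgroup, and so is conjugate into $H_t(O)$. The ratio is therefore $1$. \qed

\medskip
The next lemma is the reduction formula of \cite[\S\S9,10]{DR09}; compare \cite[\S6]{KV12}. We include the argument to make clear that it uses nothing about $p$ or $q$.

\begin{lem} \label{lem:red} Let $c$ be a $G'(F)$-invariant function on $\mc J$, and let $\gamma\in G'(F)$ be compact, regular and elliptic. Then
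\[ \sum_{j\in\mc J/\sim}c(j)f_{j,\theta}(\gamma)=\sum_t\theta(t)\sum_{\{j\in\mc J\,:\,j(t)=\gamma_s\}/\sim}c(j)\,f^{G'_{\gamma_s}}_{j,1}(\gamma_u). \]
Here $t$ runs over the elements of $S(O)$ of order prime to $p$, and on the right both $\sim$ and $f_{j,1}$ are formed in $G'_{\gamma_s}$.
\end{lem}
\pf If a term on either side is non-zero, then $\gamma\in P_j$. Fix $j$ with this property. The elements $\gamma_s$ and $\gamma_u$ lie in $P_j$ and reduce to the Jordan decomposition of $\bar\gamma$. Let $\ts C$ be the connected centralizer of $\bar\gamma_s$ in $\ts G_j$. By \cite[Theorem 4.2]{DL76},
\[ R^\theta_{\ts S}(\bar\gamma)=\sum_{\bar\jmath}\theta\big(\bar\jmath^{\,-1}(\bar\gamma_s)\big)\,Q^{\ts C}_{\bar\jmath}(\bar\gamma_u), \]
where $Q$ is the Green function, and $\bar\jmath$ runs over the $\ts C(k)$-classes of embeddings $\ts S\rw\ts C$ that are $\ts G_j(k)$-conjugate to the reduction of $j$.

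The order of $\gamma_s$ is prime to $p$, so its centralizer in the parahoric group scheme is smooth. The identity component is the parahoric group scheme of $G'_{\gamma_s}$ at $x_j$, and has reductive quotient $\ts C$. It contains $\gamma_u$, because the component group of the centralizer of $\bar\gamma_s$ has order prime to $p$. A maximal torus in the reductive quotient of a parahoric group lifts to an unramified maximal torus, uniquely up to conjugation by the pro-unipotent radical \cite[\S2]{DeB06}. Apply this in both $G'$ and $G'_{\gamma_s}$. It identifies the classes $\bar\jmath$ with the $\sim$-classes, formed in $G'_{\gamma_s}$, of the $P_j$-conjugates of $j$ whose image contains $\gamma_s$. Now sum over $j\in\mc J/\sim$. \qed

\subsection{Proof of the elliptic identity} \label{sec:proof}

\pf (of Theorem \ref{thm:ell})\\
If $\gamma$ is not the product of an element of $A(F)$ and an integral element, then all terms in both parts vanish. By (T2), it is therefore enough to treat compact $\gamma$. Note that $\xi$ is trivial on $S(O)$. Write $G'$ as a rigid inner twist $(\psi,z)$ and normalize $\Delta$ by (T1). We claim that
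\begin{equation} \label{eq:main} \sum_{j\in\mc J/\sim}\Delta(j_H,j)f_{j,\theta}(\gamma)=\sum_t\theta(t)\sum_{u_H}\Delta(tu_H,\gamma)\frac{D^H(tu_H)}{D^{G'}(\gamma)}\,S\Theta^{H_t}_1(u_H). \end{equation}
Here $u_H$ runs over the $H_t$-stable classes of topologically unipotent elements of $H_t(F)$ such that $tu_H$ is related to $\gamma$. The function $S\Theta^{H_t}_1$ is formed with $j_H$, and is stable on these elements by Proposition \ref{pro:tu}.

Expand the left hand side by Lemma \ref{lem:red} and fix $t$. Consider the cosets $gG_t\subset G(\bar F)$ with $\psi(gtg^{-1})=\gamma_s$. Call one \emph{rational} if the cocycle $w\mapsto g^{-1}z_w\,w(g)$ takes values in $G_t$. This cocycle and $\psi\circ\Ad(g)$ then make $G'_{\gamma_s}$ a rigid inner twist of $G_t$. So (T1) and $\Delta_{0,t}$ give a transfer factor $\Delta_g$ for $(G'_{\gamma_s},H_t)$. We sort both sides of \eqref{eq:main} according to rational cosets.

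An embedding $j\in\mc J$ with $j(t)=\gamma_s$ has the form $\psi\circ\Ad(g)\circ j_0$, with $g$ unique modulo $S$ and with cocycle in $S$. So it determines a rational coset. The embeddings belonging to a given coset form the stable class of $j_0$ in the inner twist $G'_{\gamma_s}$. The invariant $\inv(j_0,j)$ is the same whether computed in $G$ or in $G_t$. Hence $\Delta(j_H,j)=\Delta_g(j_H,j)$.

Given $u_H$, choose $u\in G_t(F)$ related to it. Then $\gamma=\psi(gtug^{-1})$, with $g$ unique modulo $T_u\subset G_t$ and with cocycle in $T_u$. So $u_H$ also determines a rational coset, which does not depend on the choice of $u$. The classes $u_H$ belonging to a given coset are exactly those related to $\gamma_u$ in the inner twist $G'_{\gamma_s}$. Only those that are integral in $H_t$ contribute. For them, Lemma \ref{lem:desc} and the equality $\inv(tu,\gamma)=\inv(u,\gamma_u)$ give $\Delta(tu_H,\gamma)=\Delta_g(u_H,\gamma_u)$.

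The contributions of a rational coset to the two sides of \eqref{eq:main} are thus the two sides of Theorem \ref{thm:ell}(2) for $(G'_{\gamma_s},H_t)$ at $\gamma_u$, multiplied by $\theta(t)$. They agree by Proposition \ref{pro:tu}. This proves \eqref{eq:main}.

For $H=G$ and $\dot s=1$, the right hand side of \eqref{eq:main} depends only on the stable class of $\gamma$. This gives part 1. The same case, applied to the group $H$, reads
\[ S\Theta^H_\theta(\gamma_H)=\sum_t\theta(t)\sum_{u_H}S\Theta^{H_t}_1(u_H), \]
where now $tu_H$ is stably conjugate to $\gamma_H$. Inserting this into the definition of $\Lift S\Theta^H_\theta(\gamma)$ yields the right hand side of \eqref{eq:main}. This gives part 2. \qed

\subsection{Stability and endoscopy for the packets}

For a non-singular depth-zero character $\theta$ of $S(F)$, consider the virtual character
\[ \Sigma^{G'}_\theta=e(G')\sum_{j\in\mc J/G'(F)}\Theta_{\pi_{j,\theta}}. \]

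\begin{thm} \label{thm:main} Let $F$ be any finite extension of $\Q_p$, let $G'$ be any inner form of an unramified group $G$, and let $\theta$ be non-singular for $G$.
\begin{enumerate}
\item If $\gamma\in G(F)$ and $\gamma'\in G'(F)$ are regular and stably conjugate, then $\Sigma^G_\theta(\gamma)=\Sigma^{G'}_\theta(\gamma')$.
\item For $(H,s,\eta)$, $j_H$ and $\Delta$ as in Section \ref{sec:tf}, we have on the whole regular set
\[ \Lift\Sigma^H_\theta=(-1)^{\rk G-\rk H}\,e(G')\sum_{j\in\mc J/G'(F)}\Delta(j_H,j)\,\Theta_{\pi_{j,\theta\xi}}. \]
\end{enumerate}
\end{thm}
\pf The character $\theta$ is also non-singular for $H$, and $\theta\xi$ is non-singular for $G$. After twisting by positive real characters, we may assume that $\theta$ and $\xi$ are unitary. By \eqref{eq:frob}, on the elliptic set we have $\Sigma^{G'}_\theta=(-1)^{\rk G-\rk S}S\Theta_\theta^{G'}$. So both statements hold on the elliptic set, by Theorem \ref{thm:ell}.

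All the representations involved are supercuspidal. By Fact \ref{fct:arthur}(2), $\Sigma^G_\theta$ and $\Sigma^H_\theta$ are stable. As $G$ and $H$ are elliptic endoscopic groups of $G'$, their lifts to $G'(F)$ are elliptic characters. By Fact \ref{fct:arthur}(1), the identities hold everywhere. \qed

\medskip
Finally we translate this into the language of \cite{Kal10}. A parameter $\phi$ as in the introduction factors through the $L$-group of an elliptic unramified torus $j_0:S\rw G$, defined over $O$, by the $L$-embedding given by unramified $\chi$-data. This yields a regular, and in particular non-singular, depth-zero character $\theta_\phi$ of $S(F)$, and an identification $S_\phi=\hat S^\Gamma$. The characters $\rho$ of $S_\phi$ above a basic class $b$ correspond to the $G^b(F)$-classes of embeddings $j\in\mc J$, in such a way that
\[ \pi_\rho=\pi_{j,\theta_\phi},\qquad\rho(s)=\<\inv(j_0,j),s\>^{-1}; \]
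see \cite[\S\S3.3,4.2]{Kal10}. That paper assumes $p$ odd, but this recipe makes equal sense for $p=2$.

The transfer factor $\Delta_o$ for $G^b$ is defined in \cite[\S2.2]{Kal10} by the formula in (T1), with $\inv$ taken in $\mathbf B(T_\gamma)$, and with $\Delta_0$ replaced by the Whittaker normalization for a generic character of depth zero at $o$. It is shown there to be a transfer factor when $Z(G)$ is connected. The identity to be checked for this is unchanged when $(G,s)$ is replaced by $(G_1,s_1)$ from Section \ref{sec:tu}. So it holds for any center.

\begin{cor} \label{cor:packets} For every $p$-adic field $F$ and every unramified $G$, the functions $\Theta^1_{\phi,b}$ agree on stably conjugate regular elements. If $\phi=\eta\circ\phi^H$ for an unramified extended endoscopic triple $(H,s,\eta)$, then for the factor $\Delta_o$ and every basic $b$,
\[ \Lift^{G^b}_H\Theta^1_{\phi^H,1}=\Theta^s_{\phi,b}. \]
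\end{cor}
\pf We have $\Theta^1_{\phi,b}=\Sigma^{G^b}_{\theta_\phi}$, so the first statement is Theorem \ref{thm:main}(1). The parameter $\phi^H$ gives an embedding $j_H:S\rw H$ related to $j_0$. By the definition of $\Delta_{III_2}$, we have $\theta_\phi=\theta_{\phi^H}\xi$.

The Whittaker normalization is $\Delta_0$ times the root number of the unramified virtual representation $X^*(T)_\C-X^*(T_H)_\C$, where $T_H$ is the torus in the pinning of $H$. The additive character is trivial on $\varpi O$ but not on $O$. So the root number is the determinant of Frobenius on this virtual representation, which is $(-1)^{\rk G-\rk H}$. Hence $\Delta_o(j_H,j)=(-1)^{\rk G-\rk H}\rho(s)$, and the second statement is Theorem \ref{thm:main}(2). \qed

\begin{thebibliography}{LMW18}
\small
\bibitem[Art93]{Art93} J. Arthur, \emph{On elliptic tempered characters}, Acta Math. 171 (1993).
\bibitem[Art96]{Art96} J. Arthur, \emph{On local character relations}, Selecta Math. 2 (1996).
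\bibitem[BI26]{BI26} S. Bartling, K. Ito, \emph{Close fields, affine Springer fibers and fundamental lemmas}, arXiv:2603.18574.
\bibitem[BM89]{BM89} D. Barbasch, A. Moy, \emph{A unitarity criterion for $p$-adic groups}, Invent. Math. 98 (1989).
\bibitem[BV21]{BV21} R. Bezrukavnikov, Y. Varshavsky, \emph{Affine Springer fibers and depth zero $L$-packets}, arXiv:2104.13123.
\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem[Cas77]{Cas77} W. Casselman, \emph{Characters and Jacquet modules}, Math. Ann. 230 (1977).
\bibitem[Clo90]{Clo90} L. Clozel, \emph{The fundamental lemma for stable base change}, Duke Math. J. 61 (1990).
\bibitem[Cot26]{Cot26} S. Cotner, \emph{Modular functoriality for finite groups}, arXiv:2609.17060.
\bibitem[DeB06]{DeB06} S. DeBacker, \emph{Parameterizing conjugacy classes of maximal unramified tori via Bruhat--Tits theory}, Michigan Math. J. 54 (2006).
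\bibitem[DL76]{DL76} P. Deligne, G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
\bibitem[DM85]{DM85} F. Digne, J. Michel, \emph{Fonctions $L$ des vari\'et\'es de Deligne--Lusztig et descente de Shintani}, M\'em. Soc. Math. France 20 (1985).
\bibitem[DR09]{DR09} S. DeBacker, M. Reeder, \emph{Depth-zero supercuspidal $L$-packets and their stability}, Ann. of Math. 169 (2009).
\bibitem[EM97]{EM97} S. Evens, I. Mirkovi\'c, \emph{Fourier transform and the Iwahori--Matsumoto involution}, Duke Math. J. 86 (1997).
\bibitem[FKS23]{FKS23} J. Fintzen, T. Kaletha, L. Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. 172 (2023).
\bibitem[Fu]{Fu} C. Fu, \emph{Stability of elliptic Fargues--Scholze $L$-packets}, preprint.
\bibitem[Hal93]{Hal93} T. Hales, \emph{A simple definition of transfer factors for unramified groups}, Contemp. Math. 145 (1993).
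\bibitem[Hal95]{Hal95} T. Hales, \emph{On the fundamental lemma for standard endoscopy: reduction to unit elements}, Canad. J. Math. 47 (1995).
\bibitem[HR08]{HR08} T. Haines, M. Rapoport, \emph{On parahoric subgroups}, Adv. Math. 219 (2008).
\bibitem[Kal09]{Kal09} T. Kaletha, \emph{Endoscopic character identities for depth-zero supercuspidal $L$-packets}, arXiv:0909.1533; Duke Math. J. 158 (2011).
\bibitem[Kal10]{Kal10} T. Kaletha, \emph{Supercuspidal $L$-packets via isocrystals}, Amer. J. Math. 136 (2014). Section numbers refer to the arXiv preprint.
\bibitem[Kal16]{Kal16} T. Kaletha, \emph{Rigid inner forms of real and $p$-adic groups}, Ann. of Math. 184 (2016).
\bibitem[Kal19]{Kal19} T. Kaletha, \emph{Supercuspidal $L$-packets}, arXiv:1912.03274.
\bibitem[Kat82]{Kat82} S. Kato, \emph{Irreducibility of principal series representations for Hecke algebras of affine type}, J. Fac. Sci. Univ. Tokyo 28 (1982).
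\bibitem[Kot82]{Kot82} R. Kottwitz, \emph{Rational conjugacy classes in reductive groups}, Duke Math. J. 49 (1982).
\bibitem[Kot85]{Kot85} R. Kottwitz, \emph{Isocrystals with additional structure}, Compositio Math. 56 (1985).
\bibitem[Kot86a]{Kot86a} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).
\bibitem[Kot86b]{Kot86b} R. Kottwitz, \emph{Base change for unit elements of Hecke algebras}, Compositio Math. 60 (1986).
\bibitem[Kot10]{Kot10} R. Kottwitz, \emph{Comparison of two versions of twisted transfer factors}, Appendix A to S. Morel, \emph{On the cohomology of certain non-compact Shimura varieties}, Ann. of Math. Studies 173, 2010.
\bibitem[KV06]{KV06} D. Kazhdan, Y. Varshavsky, \emph{Endoscopic decomposition of certain depth zero representations}, Progr. Math. 243 (2006).
\bibitem[KV12]{KV12} D. Kazhdan, Y. Varshavsky, \emph{On endoscopic transfer of Deligne--Lusztig functions}, Duke Math. J. 161 (2012).
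\bibitem[KV]{KV26} D. Kazhdan, Y. Varshavsky, \emph{Endoscopic decomposition of elliptic Fargues--Scholze $L$-packets}, preprint.
\bibitem[Lab90]{Lab90} J.-P. Labesse, \emph{Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable}, Duke Math. J. 61 (1990).
\bibitem[LMW18]{LMW18} B. Lemaire, C. M{\oe}glin, J.-L. Waldspurger, \emph{Le lemme fondamental pour l'endoscopie tordue: r\'eductions}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018); arXiv:1506.03383.
\bibitem[LS87]{LS87} R. Langlands, D. Shelstad, \emph{On the definition of transfer factors}, Math. Ann. 278 (1987).
\bibitem[LS90]{LS90} R. Langlands, D. Shelstad, \emph{Descent for transfer factors}, The Grothendieck Festschrift II, 1990.
\bibitem[Lus84]{Lus84} G. Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Studies 107, 1984.
\bibitem[Lus89]{Lus89} G. Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. 2 (1989).
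\bibitem[LW]{LW} B. Lemaire, J.-L. Waldspurger, \emph{Le lemme fondamental pour l'endoscopie tordue: le cas o\`u le groupe endoscopique elliptique non ramifi\'e est un tore}, arXiv:1511.08606.
\bibitem[MW16]{MW16} C. M{\oe}glin, J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. 316, 317, 2016.
\bibitem[Ngo10]{Ngo10} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Rog88]{Rog88} J. Rogawski, \emph{Trace Paley--Wiener theorem in the twisted case}, Trans. Amer. Math. Soc. 309 (1988).
\bibitem[Sol12]{Sol12} M. Solleveld, \emph{On the classification of irreducible representations of affine Hecke algebras with unequal parameters}, Represent. Theory 16 (2012).
\bibitem[Yun14]{Yun14} Z. Yun, \emph{The spherical part of the local and global Springer actions}, Math. Ann. 359 (2014).
\end{thebibliography}

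\end{document}
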